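\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\title{On the coarse rigidity of Torelli subgroups of $\Out(F_n)$}
\author{Claude}
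\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n\geq 4$ we prove that the Torelli subgroup of $\Out(F_n)$ is quasi-isometrically rigid, with quasi-isometry group $\Out(F_n)$. More generally, let $\Gamma\leq\Out(F_n)$ be any subgroup, finitely generated or not, which contains a term of the Andreadakis--Johnson filtration. Then every coarse equivalence from a countable group to $\Gamma$ is at bounded distance from a virtual isomorphism. The main step is a unique continuation theorem: a coarse self-equivalence of $\Gamma$ which is near the identity on a large ball is near the identity everywhere.
\end{abstract}

\section*{Introduction}

A non-uniform lattice in a simple Lie group can almost always be recovered from its large-scale geometry. Schwartz \cite{Sch} proved this in rank one, with the exception of Fuchsian groups, and Eskin \cite{Es} proved it in higher rank. In both cases every quasi-isometry of the lattice is at bounded distance from a commensuration. Hamenst\"adt \cite{Ha} and Behrstock, Kleiner, Minsky and Mosher \cite{BKMM} later reached the same conclusion for mapping class groups.

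The large-scale geometry of $\Out(F_n)$ is that of the Bestvina--Feighn bordification of Outer space \cite{BF}, or equivalently of the jewel space of Bux, Smillie and Vogtmann \cite{BSV}. Those papers study one invariant of this geometry, its connectivity at infinity. It is natural to ask whether the geometry determines the group, and several neighboring rigidity theorems suggest that it does. Bridson and Vogtmann \cite{BV} found the simplicial automorphisms of the spine of Outer space. Farb and Handel \cite{FH} and Horbez and Wade \cite{HW} showed that $\Out(F_n)$ is its own abstract commensurator. Guirardel and Horbez \cite{GH} proved rigidity for measure equivalence; they recorded the quasi-isometric question as open, and pointed to the lack of a distance formula. Algebraic rigidity also holds for many subgroups of infinite index, including the Torelli subgroup and the deeper terms of the Andreadakis--Johnson filtration \cite{HW,HHW}. For these subgroups the geometric question presents a further difficulty. They may be distorted, and need not be finitely generated, so their coarse equivalences have no reason to induce homeomorphisms of any asymptotic cone that we can analyze.

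In this paper we prove geometric rigidity for all of these groups when $n\geq4$. Suppose $\Gamma\leq\Out(F_n)$ contains a nontrivial power of each conjugate of a single twist, of a type specified in Definition~\ref{def:ample}. We show that every coarse equivalence from a countable group to $\Gamma$ is at bounded distance from a virtual isomorphism (Theorem~\ref{thm:main}). Together with a theorem of Hensel, Horbez and Wade \cite{HHW}, this shows that the group of coarse self-equivalences of each term of the Andreadakis--Johnson filtration is $\Out(F_n)$. It also shows that the coarse geometry of the preimage of a subgroup of $GL(n,\Z)$ determines that subgroup up to conjugacy and commensurability. The case $\Gamma=\Out(F_n)$ is included.

We use no distance formula. A pigeonhole argument reduces the theorem to a statement about maps which are already near the identity on a large ball. Such a map can be followed out of the ball along the twist group $F_{n-1}\times F_{n-1}$ of a free splitting, because the cosets of each factor separate the asymptotic cones of $\Out(F_n)$. We deal with distortion by testing the map on random trees.

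Several ingredients have precedents. Separation in asymptotic cones was used to prove rigidity by Kapovich and Leeb \cite{KL}. Our twisting numbers are close to those of Clay and Pettet \cite{CP}, and Section~\ref{sec:vertical} is in the spirit of Mosher's work on fiber-preserving quasi-isometries \cite{Mo2}. Twist groups are central to \cite{HW,HHW,GH}. Playing exponential growth against distortion is a familiar idea; for coarse embeddings of products of trees in the hierarchically hyperbolic setting see Hagen and Sisto \cite{HS}.

\section{Background: coarse embeddings and twists}\label{sec:background}

Throughout, $n\geq4$ and $G=\Out(F_n)$ has a left-invariant word metric $d$, with $|g|=d(1,g)$. Subgroups of $G$ carry the restriction of $d$. Any other countable group carries a left-invariant metric with finite balls.

Let $\rho\colon[0,\infty)\to[0,\infty)$ be nondecreasing. A map $f$ is a {\em $\rho$-embedding} if
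\[
d(f(x),f(y))\leq\rho(d(x,y))\qquad\text{and}\qquad d(x,y)\leq\rho(d(f(x),f(y)))
\]
for all $x,y$. A {\em coarse embedding} is a $\rho$-embedding for some $\rho$. A {\em coarse equivalence} is a coarse embedding with coarsely dense image. These notions do not depend on the choice of metrics, and between finitely generated groups the coarse equivalences are the quasi-isometries. Two maps are {\em close} on a set if they are at bounded distance there. For $\Gamma\leq G$ and $f\colon\Gamma\to G$, the {\em displacement} of $f$ at $z$ is $d(f(z),z)$. If $f$ is a $\rho$-embedding and $z\in\Gamma$, then so is $f_z(x)=z^{-1}f(zx)$.

If $\xi\neq\eta$ are ends of a tree and $\zeta,\zeta'$ are other ends, the {\em cross-ratio} $[\xi,\eta;\zeta,\zeta']$ is the signed distance from the projection of $\zeta$ to the projection of $\zeta'$ along the line from $\xi$ to $\eta$. A quasi-isometric embedding of trees preserves medians up to bounded error. It changes the size of a cross-ratio, and the distance between two lines, by bounded multiplicative and additive amounts, and it preserves the sign of large cross-ratios. A $\rho$-embedding between finitely generated free groups is a quasi-isometric embedding with constants depending only on $\rho$, since a uniform neighborhood of its image is a subtree.

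Fix a basis $a_1,\ldots,a_{n-2},b,c$ of $F_n$, and set
\[
B=\langle a_1,\ldots,a_{n-2}\rangle,\qquad A=B*\langle b\rangle .
\]
Let $N\leq G$ consist of the classes of automorphisms which preserve $A$ and send $c$ into $AcA$. The stabilizer of the conjugacy class $[A]$ is $N\cup N\iota$, where $\iota$ inverts $c$. Each element of $N$ has one representative of this kind with $c\mapsto cA$, and one with $c\mapsto Ac$. Restricting them to $A$ gives homomorphisms $\pi_1,\pi_2\colon N\to\Aut(A)$. They identify $N$ with the group of pairs of automorphisms of $A$ having the same outer class.

For $y_1,y_2\in A$, the {\em twist} $(y_1,y_2)\in N$ fixes $A$ and sends $c$ to $y_1^{-1}cy_2$. We have $\pi_i(y_1,y_2)=\ad(y_i)$. The twists form a group $P=A\times A$, whose factors
\[
H=A\times1=\ker\pi_2,\qquad V=1\times A=\ker\pi_1
\]
we call {\em horizontal} and {\em vertical}. Conjugation by $N$ acts on $H$ through $\pi_1$ and on $V$ through $\pi_2$.

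\begin{definition}\label{def:ample}
A subgroup $\Gamma\leq G$ is {\em ample} if, for some nontrivial $w\in B$, it contains a nontrivial power of every $G$-conjugate of the twist $(1,w)$.
\end{definition}

This is a variant of the twist-rich condition of \cite{HW,HHW}. It does not depend on the basis, and it passes to conjugates, to larger subgroups and to subgroups of finite index. Conjugation by $\iota$ exchanges $H$ and $V$, so each statement below has a {\em mirror image} in which their roles are reversed.

\begin{example}
Let $\gamma_k$ denote the lower central series. The $k$-th term of the Andreadakis--Johnson filtration is the kernel of $G\to\Out(F_n/\gamma_{k+1}F_n)$, and the first term is the Torelli subgroup. The $k$-th term is normal and contains $(1,w)$ for all $w\in\gamma_{k+1}B$, so it is ample. The same applies with any nontrivial verbal subgroup in place of $\gamma_{k+1}F_n$, for instance to the kernels of the actions on free solvable and free Burnside groups.
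\end{example}

From now on $\Gamma$ is an ample subgroup and $w$ is as in Definition~\ref{def:ample}. Set
\[
V_\Gamma=\{y\in A\mid(1,y)\in\Gamma\},\qquad A_\Gamma=\{y\in A\mid (y,1),(1,y)\in\Gamma\}.
\]
Then $A_\Gamma$ contains a nontrivial power of $\alpha(w)$ for every $\alpha\in\Aut(A)$.

\begin{lemma}\label{lem:centralizer}
Let $K\leq A$ be a nonabelian subgroup which is not fixed pointwise by any nontrivial automorphism of $A$. Then the centralizer of $K\times1$ in $G$ is $V$.
\end{lemma}

\begin{proof}
Consider a reduced cyclic word $c^{\pm1}y_1\cdots c^{\pm1}y_k$ with $k\geq1$ and $y_i\in A$. The twist $(y,1)$ cancels no letters $c^{\pm1}$. It replaces some $y_i$ by $yy_i$, by $y_iy^{-1}$, or, with $y_i\neq1$, by $yy_iy^{-1}$. This takes infinitely many values as $y$ runs over $K$. So the conjugacy classes fixed by $K\times 1$ are exactly those which meet $A$.

An element $g$ of the centralizer permutes these classes. A finitely generated group of elliptic isometries of a tree has a fixed point, so $g$ carries $A$ into a conjugate of $A$, and hence onto it. Elements of $N\iota$ conjugate $H$ to $V$, so $g\in N$. Then $\pi_1(g)$ fixes $K$, so $g\in\ker\pi_1=V$.
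\end{proof}

\section{Rigidity and unique continuation}\label{sec:reduction}

Our goal is the following theorem.

\begin{theorem}\label{thm:main}
Let $n\geq4$, let $\Gamma\leq\Out(F_n)$ be ample, and let $F\colon\Lambda\to\Gamma$ be a coarse equivalence from a countable group $\Lambda$. Then on some finite index subgroup of $\Lambda$ the map $F$ is close to a homomorphism with finite kernel and finite index image.
\end{theorem}

In this section we derive its consequences and reduce it to a local statement. For the consequences we use the following theorem of Hensel, Horbez and Wade \cite{HHW}. If $n\geq 4$ and a subgroup of $G$ contains a finite index subgroup of a term of the Andreadakis--Johnson filtration, then every injective homomorphism from it to $G$ is conjugation by an element of $G$.

\begin{corollary}\label{cor:johnson}
Suppose $\Gamma\leq G$ contains a finite index subgroup of a term of the Andreadakis--Johnson filtration. Then every coarse equivalence from $\Gamma$ to a subgroup $\Gamma'$ of $G$ is close to left multiplication by a unique $g\in G$, and $g\Gamma g^{-1}$ is commensurable with $\Gamma'$. If $\Gamma$ is normal, its group of coarse self-equivalences modulo closeness is $\Out(F_n)$. In particular this is the quasi-isometry group of the Torelli subgroup.
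\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to a coarse inverse. Since $G$ is virtually torsion-free, the given map is close to an isomorphism between finite index subgroups. This has the form $x\mapsto gxg^{-1}$, which is close to $x\mapsto gx$. If left multiplication by $g$ is close to the identity on $\Gamma$, then $g$ has finitely many $\Gamma$-conjugates. It therefore centralizes an ample subgroup, and $g\in H\cap V=1$ by Lemma~\ref{lem:centralizer} and its mirror image. Finally, if $\Gamma$ is normal then every $g\in G$ occurs.
\end{proof}

\begin{corollary}
The preimages in $\Out(F_n)$ of two subgroups of $GL(n,\Z)$ are coarsely equivalent if and only if one subgroup is commensurable with a conjugate of the other.\qed
\end{corollary}

Here is the local statement.

\begin{definition}
A subgroup $\Delta\leq\Gamma$ has {\em unique continuation} if for every $\rho$ there is an $R$ such that the following hold for each coarse equivalence $f\colon\Gamma\to\Gamma$ which is a $\rho$-embedding.
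\begin{enumerate}
\item[(a)] If $f$ has displacement at most $\rho(0)$ on the $R$-ball about $1$ in $\Gamma$, then $f$ is close to the identity on $\Delta$.
\item[(b)] If $f$ is close to the identity on $\Delta$, then its displacement on $\Delta$ is at most $R$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:periodic}
Suppose $\Delta\leq \Gamma$ has unique continuation and $E\colon\Gamma\to\Lambda$ is a coarse equivalence. Let $\Xi\leq\Delta\times\Lambda$ be the group of pairs $(g,\lambda)$ such that $x\mapsto E(gx)$ and $x\mapsto\lambda E(x)$ are close on $\Delta$. Then $\Xi$ projects onto a finite index subgroup of $\Delta$, and $d(E(g),\lambda)$ is bounded on $\Xi$.
\end{lemma}

\begin{proof}
Let $\bar E$ be a coarse inverse, and let group elements also stand for left multiplications. There is one $\rho$ such that all the maps $g^{-1}\bar E\lambda^{-1}Eg'$ are $\rho$-embeddings and $\bar EE$ has displacement at most $\rho(0)$. Take the corresponding $R$.

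If $(g,\lambda)\in\Xi$, then (b) bounds the displacement of $\bar E\lambda^{-1}Eg$ at $1$. This bounds $d(E(g),\lambda)$.

As $g$ runs over $\Delta$, the maps $x\mapsto E(g)^{-1}E(gx)$ have only finitely many restrictions to the $R$-ball. Suppose $g$ and $g'$ give the same one, and put $\lambda=E(g')E(g)^{-1}$. Then (a) applies to $g^{-1}\bar E\lambda^{-1}Eg'$, and it shows that $(g'g^{-1},\lambda)\in\Xi$. So the index is finite.
\end{proof}

In Section~\ref{sec:proof} we will prove

\begin{theorem}\label{thm:continuation}
The subgroup $\Delta=\Gamma$ has unique continuation.
\end{theorem}

Theorem~\ref{thm:main} follows. Apply Lemma~\ref{lem:periodic} to a coarse inverse $E$ of $F$, and intersect $\Xi$ with $\Gamma_0\times\Lambda$, where $\Gamma_0\leq\Gamma$ is torsion-free of finite index. The intersection meets $\Gamma_0\times1$ in a finite group, hence trivially. It is therefore the graph of a homomorphism $\Lambda_1\to\Gamma_0$, where $\Lambda_1\leq\Lambda$. This homomorphism is close to $F$ and has finite index image. Since $F$ is a coarse equivalence, the kernel is finite and $\Lambda_1$ has finite index.

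\section{A free group of twists and its projection}\label{sec:projection}

In this section we find a free group $U$ of horizontal twists in $\Gamma$ such that the cosets of $V$ through $U$ separate the asymptotic cones of $G$. We also show that these cosets remain tree-like in the cones, although $V$ is distorted.

\subsection{The projection}

\begin{lemma}\label{lem:generic}
There is a nontrivial $u\in A_\Gamma$ such that $P$ has finite index in the stabilizer $\Stab[u]\leq G$ of its conjugacy class.
\end{lemma}

\begin{proof}
We make $u$ strictly minimal in $A$, in the sense of \cite{KSS}. Let $k=n-1\geq3$. The star graph of a cyclic word in $A$ has the $2k$ letters as its vertices, and an edge from $x$ to $y^{-1}$ for each occurrence of $xy$. A Whitehead automorphism which is neither inner nor a signed permutation is given by a set $S$ of letters with $|S|,|S^c|\geq2$ and a letter $x\in S$ with $x^{-1}\notin S$. It changes the cyclic length by the number of edges from $S$ to $S^c$ minus the valence of $x$ \cite[I.4.16]{LS}.

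Choose a cyclically reduced $w'\in\Aut(A)w$ which is not a power of a letter. Superimpose the star graphs of the words $\sigma(w')$, for all signed permutations $\sigma$. By symmetry the result has some number $p>0$ of edges between any letters $x$ and $y\neq x^{\pm1}$, and some number $q\geq 0$ between $x$ and $x^{-1}$. Each valence is $(2k-2)p+q$. The number of edges from $S$ to $S^c$ is at least $2(2k-3)p+q$, which is larger.

Choose pairwise non-commuting conjugates $w_\sigma$ of the $\sigma(w')$. Let $u=\prod_\sigma w_\sigma^M$, where $M$ is large and chosen so that every $w_\sigma^M$ is in $A_\Gamma$. The star graph of $u$ differs from $M$ times the graph above by a bounded number of edges. So each of the Whitehead automorphisms just described lengthens $[u]$ and all its images under signed permutations. By peak reduction \cite[I.4.17]{LS}, the stabilizer of $[u]$ in $\Out(A)$ consists of signed permutations, so it is finite.

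In particular $u$ lies in no proper free factor of $A$. So $A$ is the smallest free factor of $F_n$ containing $u$, and $\Stab[u]\leq\Stab[A]$. The lemma follows, since $P$ is the kernel of $N\to\Out(A)$.
\end{proof}

\begin{proposition}\label{prop:projection}
There are a rank two free subgroup $U=\langle u_1,u_2\rangle\leq A_\Gamma$, with word metric $d_U$, and a $1$-Lipschitz map $\pi\colon G\to U$ with the following properties.
\begin{enumerate}
\item For each $r$, if $x$ is far enough from $P$ and $d(x,x')\leq r$, then $d_U(\pi(x),\pi(x'))\leq1$.
\item On $P$ we have $\pi(y_1,y_2)=\pi_0(y_1)$. Here $\pi_0\colon A\to U$ is $U$-equivariant, and $\pi_0(y)$ depends only on the projection of $y$ to the minimal $U$-subtree of the Cayley tree of $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u'$ be an $A_\Gamma$-conjugate of $u$ which does not commute with $u$. For $x\in G$ let $\cC_x$ be the Cayley tree of $F_n$, with the action precomposed by a representative of $x^{-1}$. Identify its ends equivariantly with $\partial F_n$. Write $[\ ]_x$ for its cross-ratio and $\ell_x$ for the translation length of $u$ and $u'$. For $\xi\in\partial F_n-\partial A$ define twisting numbers
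\[
t_1(\xi,x)=\frac{[u^{-\infty},u^{\infty};u'^{\infty},\xi]_x}{\ell_x},\qquad
t_2(\xi,x)=\frac{[u'^{-\infty},u'^{\infty};u^{\infty},\xi]_x}{\ell_x}.
\]
The two axes overlap in less than $\ell_x$, since otherwise $u^{-1}u'$ or $uu'$ would fix a point. Hence
\begin{equation}\label{eq:min}
\min(|t_1(\xi,x)|,|t_2(\xi,x)|)\leq1 .
\end{equation}
For each $r$ there is a $K(r)$ such that, when $d(x,x')\leq r$, a cross-ratio of size at least $K(r)$ in $\cC_x$ has the same sign in $\cC_{x'}$. Apply this to
\[
[u^{-\infty},u^{\infty};u^ju'^{\infty},\xi]_x=(t_1(\xi,x)-j)\ell_x,\qquad j\in\Z,
\]
and to the corresponding formula for $t_2$. We obtain
\begin{equation}\label{eq:slow}
|t_i(\xi,x)-t_i(\xi,x')|\leq1+K(r)/\ell_x\qquad\text{if }d(x,x')\leq r.
\end{equation}

Fix an integer $m>K(1)+3$, and put $u_1=u^{2m}$ and $u_2=u'^{2m}$. For $s=u_i$ let $E_s(x)=\{t_i\geq m\}$, and for $s=u_i^{-1}$ let $E_s(x)=\{t_i<-m\}$. By \eqref{eq:min} these sets come from four disjoint half-trees of $\cC_x$, and $s$ maps the complement of $E_{s^{-1}}(x)$ onto $E_s(x)$. This is the usual Schottky picture. Thus $U$ is free on $u_1,u_2$, and the complement $\Delta_x$ of the four sets is a fundamental domain for $U$ on $\partial F_n-\partial A$. Define $\pi(x)\in U$ by $c^\infty\in\pi(x)\Delta_x$.

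Suppose the reduced word $\pi(x)^{-1}\pi(x')$ begins with two letters $ss'$. Then the point $s^{-1}\pi(x)^{-1}c^\infty$ lies in both $E_{s^{-1}}(x)$ and $E_{s'}(x')$. Since $s'\neq s^{-1}$, it follows from \eqref{eq:min} that one of its twisting numbers changes by at least $m-1$ between $x$ and $x'$. By \eqref{eq:slow} this cannot happen if $d(x,x')=1$, so $\pi$ is $1$-Lipschitz. Nor can it happen if $d(x,x')\leq r$ and $\ell_x\geq K(r)$. The set $\{x\mid\ell_x<K(r)\}$ is a finite union of cosets $\Stab[u]g$. By Lemma~\ref{lem:generic} it lies in a bounded neighborhood of $P$, which proves (1).

The inverse of the twist $(y_1,y_2)$ fixes $A$ and sends $c^\infty$ to an infinite word beginning with $y_1c$. This end has the same projection as $y_1$ to any line in the Cayley tree of $A$, which proves (2).
\end{proof}

\subsection{The metric on the twist group}

For $y\in A$ let $\delta(y)$ be the word length of $\ad(y)$ in $\Aut(A)$. We use the theorem of Handel and Mosher that the stabilizer of the conjugacy class of a corank one free factor is undistorted in $\Out(F_n)$ \cite[Theorem~1]{HM}. The map $\sigma$ in the next proof is Mosher's quasi-isometric section \cite{Mo1}.

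\begin{lemma}\label{lem:metric}
There is a constant $C$ such that
\begin{enumerate}
\item $C^{-1}|(y_1,y_2)|\leq\delta(y_1)+\delta(y_2)\leq C|(y_1,y_2)|$ for all $y_1,y_2\in A$;
\item $\delta(y')\leq C\delta(y)$ whenever $y'$ is a prefix of the reduced word $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a map $\mu\colon\Aut(A)\to A$ {\em natural} if $\mu(\alpha)^{-1}s(\mu(\alpha s))$ has bounded length, for all $\alpha$ and all $s$ in a finite generating set. In that case $\alpha\mapsto\alpha\ad(\mu(\alpha))$ is Lipschitz, because
\[
\alpha s\ad(\mu(\alpha s))=\alpha\ad(\mu(\alpha))\cdot\ad\big(\mu(\alpha)^{-1}s(\mu(\alpha s))\big)\,s .
\]
For a triple $\theta$ of distinct points of $\partial A$, let $\mu_\theta(\alpha)$ be the median of $\alpha^{-1}\theta$. Each $s$ fixes $1$ and coarsely preserves medians. So $\mu_\theta$ and $\med(1,\mu_\theta,\mu_{\theta'})$ are natural, with bounds independent of the triples.

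Let $\theta$ have median $1$. Then $\sigma(\alpha)=\alpha\ad(\mu_\theta(\alpha))$ sends every inner automorphism to $1$. So $\alpha\mapsto(\alpha,\sigma(\alpha))$ is a Lipschitz map $\Aut(A)\to N$ which sends $\ad(y)$ to the twist $(y,1)$. With its mirror image this gives the first inequality of (1). The second holds because $N$ is undistorted and the $\pi_i$ are homomorphisms.

For (2), let $\theta'$ have median $y'$ and use $\mu=\med(1,\mu_\theta,\mu_{\theta'})$. The resulting Lipschitz map fixes $1$ and sends $\ad(y)$ to $\ad(\med(y,1,y'))=\ad(y')$.
\end{proof}

\subsection{Asymptotic cones}\label{sec:cones}

Fix a non-principal ultrafilter and scales $r_k\to\infty$. Let $X$, $L$ and $\bU$ be the asymptotic cones, based at $1$, of $G$, of $A$ with the metric $\delta(y^{-1}y')$, and of $(U,d_U)$. Thus $X$ is a geodesic space and $\bU$ is an $\R$-tree. We call the base point $o\in\bU$. By Lemma~\ref{lem:metric}, the limit of $P$ in $X$ is a closed bi-Lipschitz copy of $L\times L$. By Proposition~\ref{prop:projection}, $\bU$ is bi-Lipschitz embedded in $L$. Set
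\[
Z=\bU\times L\subset X .
\]
This is a closed set. The map $\pi$ induces a $1$-Lipschitz map $\pi\colon X\to\bU$ which restricts to the first coordinate on $Z$. We write $\nu\colon Z\to L$ for the second coordinate, and call the sets $\{y\}\times L$ {\em leaves}.

For $e,e'\in L$, represented by sequences $e_k,e_k'$, let $[e,e']$ be the limit of the segments $[e_k,e_k']$ in the Cayley tree of $A$. By Lemma~\ref{lem:metric}(2) this does not depend on the representatives, and there is a constant $\kappa$ with
\begin{equation}\label{eq:intervals}
\diam[e,e']\leq\kappa\,d(e,e'),\qquad [e,e'']\subseteq[e,e']\cup[e',e''].
\end{equation}
A {\em tripod} is a union of three infinite rays joined at their initial point, its {\em center}.

\begin{lemma}\label{lem:L}
\begin{enumerate}
\item If $e\neq e'$ lie in a continuum $K\subset L$, then $[e,e']$ is an arc in $K$. It is the only arc from $e$ to $e'$ in $L$.
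\item Two bi-Lipschitz embeddings of a tripod in $L$ which are close agree at the center.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x\in[e,e']-\{e,e'\}$. By \eqref{eq:intervals}, the condition $x\notin[y,y']$ is an equivalence relation on $L-\{x\}$ with open classes. So $x$ separates $e$ from $e'$, and every connected set containing $e$ and $e'$ contains $[e,e']$. If two points of a tree have different projections to a segment, then both projections lie between them. So the projections to $[e_k,e'_k]$ induce a Lipschitz retraction $L\to[e,e']$. As the image of $K$, the set $[e,e']$ is a continuum. It has only two non-separating points, so it is an arc. Any arc from $e$ to $e'$ contains it, and so equals it.

(2) Let $\alpha,\beta\colon\R\to L$ be bi-Lipschitz embeddings which are close. For $|s_0|<s$ we have
\[
\alpha(s_0)\in[\alpha(-s),\beta(-s)]\cup[\beta(-s),\beta(s)]\cup[\beta(s),\alpha(s)].
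\]
For large $s$ the outer intervals are far from $\alpha(s_0)$. So $\alpha$ and $\beta$ have the same image. The center of a tripod is the intersection of its three lines.
\end{proof}

\begin{lemma}\label{lem:constant}
The map $\pi$ is locally constant on $X-Z$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:projection}(1), near a point outside $L\times L$ the map $\pi$ is $1/r$-Lipschitz for every $r$, on a ball which is independent of $r$. So it is locally constant there.

If $\pi_0(y)\neq\pi_0(y')$ for $y,y'\in A$, then $[y,y']$ meets the minimal $U$-subtree. So by \eqref{eq:intervals} each $z\in(L\times L)-Z$ is the center of a ball on whose intersection with $L\times L$ the map $\pi$ is constant. Join $z$ to any point of this ball by a geodesic. At its last point in $L\times L$ the value of $\pi$ is $\pi(z)$, and after that point $\pi$ does not change.
\end{proof}

\section{Products of trees and vertical continuation}\label{sec:products}

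For $f\colon\Gamma\to G$ define the {\em horizontal error}
\[
h_f(z)=d(f(z),zV).
\]
Since $V$ is normal in $N$, a $\rho$-embedding satisfies
\begin{equation}\label{eq:error}
h_f(zg)\leq h_f(z)+\rho(|g|)+|g|\qquad\text{for }z\in\Gamma,\ g\in\Gamma\cap N.
\end{equation}
The aim of this section is to show that a bound on the error along a horizontal ball gives a better bound along a much larger vertical ball.

\begin{proposition}\label{prop:continue}
Let $Q\leq V_\Gamma$ be finitely generated, with word length $|\cdot|_Q$. For all $\rho$ and $M$ there is an $r_0$ such that the following holds for every $r\geq r_0$, every $\rho$-embedding $f\colon\Gamma\to G$ and every $z\in\Gamma$. If
\[
h_f(z\cdot(y,1))\leq r\quad\text{for all $y\in U$ with $|y|_U\leq5r$,}
\]
then
\[
h_f(z\cdot(1,y))\leq r/2\quad\text{for all $y\in Q$ with $|y|_Q\leq Mr$.}
\]
\end{proposition}

We begin with three lemmas about the cone $X$. A {\em direction} at a point $p$ of an $\R$-tree is a component of the complement of $p$. Call the tree {\em bushy} if there are infinitely many directions at each point, and a ray from the point in each direction.

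\subsection{Embedded products}

For a line $\gamma\subset\bU$, let $t_\gamma\colon X\to\gamma\cong\R$ be $\pi$ followed by projection to $\gamma$. By Lemma~\ref{lem:constant} it is locally constant off $\gamma\times L$.

\begin{lemma}[Key Lemma]\label{lem:key}
Let $T$ and $S$ be bushy trees and let $\Phi\colon T\times S\to X$ be continuous and injective. Then $\chi=t_\gamma\circ\Phi$ depends on only one of the two coordinates.
\end{lemma}

\begin{proof}
It is enough to prove this on each rectangle $I\times J$, where $I\subset T$ and $J\subset S$ are arcs. On any rectangle, $\chi$ takes only countably many values outside $\Phi^{-1}(\gamma\times L)$. Call the remaining values {\em regular} for that rectangle. We abbreviate $\nu\circ\Phi$ to $\nu$. This map embeds each regular level set in $L$, so by Lemma~\ref{lem:L} a continuum in such a level set is arcwise connected. We will also use the fact that if a closed subset of a disk separates two points, then one of its components does.

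{\em Step 1. Suppose $\Phi(I\times J)\supseteq C\times\sigma$, for arcs $C\subset\gamma$ and $\sigma\subset L$. Then for $s\in\mathring C$ the open arc $\Phi^{-1}(\{s\}\times\mathring\sigma)$ is horizontal or vertical.}

By invariance of domain, $O=\Phi^{-1}(\mathring C\times\mathring\sigma)$ is open in the interior of $I\times J$, and $(\chi,\nu)$ are coordinates on $O$. Let $z\in O$. Choose a horizontal arc $\beta=I_0\times\{q\}\subset O$ and an arc $\beta_0\subset\mathring\beta$ with $z\in\mathring\beta_0$. Choose an arc $J'\subset S$ which starts at $q$ and otherwise misses $J$. The rectangle $\Pi=I_0\times J'$ meets $I\times J$ only in $\beta$.

Suppose $x,x'\in\beta_0$ and $\chi(x)\neq\chi(x')$. Let $s$ be a regular value for $\Pi$ strictly between these two. Some component of the level set in $\Pi$ separates $x$ from $x'$. It contains an arc $\alpha$ from a point $z_1\in(x,x')$ to a point $z_2\in\partial\Pi-[x,x']$, with interior in $\mathring\Pi$. Since $\Phi$ is injective and $\Phi(I\times J)$ already contains $\{s\}\times\sigma$, the set $\nu(\mathring\alpha)$ misses $\sigma$. Arcs in $L$ are determined by their endpoints, so $\nu(z_2)\notin\sigma$. Thus $z_2$ is on one of the three sides of $\Pi$ other than $\beta$. It follows that $d(\nu(z_1),\nu(z_2))\geq\epsilon$, for some $\epsilon>0$ which is independent of $\alpha$.

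Let $E\subset\sigma$ be the set of all points $\nu(z_1)$ which arise in this way. Suppose that $\alpha$ and $\alpha'$ give different points of $E$. Then $\nu(\alpha)$ and $\nu(\alpha')$ are disjoint, again by uniqueness of arcs. Together with a subarc of $\sigma$ they form the arc $[\nu(z_2),\nu(z_2')]$, so \eqref{eq:intervals} gives $d(\nu(z_2),\nu(z_2'))\geq\epsilon/\kappa$. These endpoints lie in a compact set, so $E$ is finite.

We have shown that $\chi$ is constant on each component of $\beta_0-\nu^{-1}(E)$. Shrink $\beta_0$ so that $\nu(\beta_0)\cap E\subseteq\{\nu(z)\}$, and let $[z,z^+]$ be one half of it. If $\nu\neq\nu(z)$ on $(z,z^+]$, then $\chi$ is constant on this half. Otherwise $\nu(z')=\nu(z)$ for some $z'\in(z,z^+]$. In that case $\nu$ is constant on $[z,z']$, since the two ends of a component of $\{\nu\neq\nu(z)\}$ in $[z,z']$ would have the same coordinates.

The same argument applies to vertical arcs. So the four horizontal and vertical germs of half-arcs at $z$ are the four germs on which $\chi$ or $\nu$ is constant. Both coordinate systems give these germs the same cyclic order, up to reversal. Hence the level arc of $\chi$ through $z$ is horizontal or vertical near $z$. The level arc is connected, which finishes Step 1.

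{\em Step 2. For a dense set of values $s$, every continuum in $\chi^{-1}(s)\cap(I\times J)$ lies in a horizontal or a vertical segment.}

Let $K\subset L$ be the compact set $\nu\big((I\times J)\cap\Phi^{-1}(Z)\big)$. Choose countably many arcs in $K$ whose pairs of endpoints are dense among the pairs of endpoints of all arcs in $K$. Choose a countable dense subset of each, and let $\Sigma$ be the countable family of their subarcs with endpoints in these subsets. By \eqref{eq:intervals}, if $\alpha\subset K$ is any arc, each compact subarc of $\mathring\alpha$ lies in $\mathring\sigma$ for some $\sigma\in\Sigma$ with $\sigma\subset\alpha$.

For $\sigma\in\Sigma$ the set $C_\sigma=\{s\mid\{s\}\times\sigma\subseteq\Phi(I\times J)\}$ is closed. By Baire's theorem, the regular values which lie on the boundary of no $C_\sigma$ are dense. For such an $s$, Step 1 shows that every arc in the level set is horizontal or vertical. So any two points of a continuum in the level set share a coordinate, and Step 2 follows.

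{\em Step 3.} Suppose $\chi$ takes different values at two points of a horizontal segment. Choose $s$ between them as in Step 2. A component of the level set separates the two points in $I\times J$, so it must be a whole segment $\{p\}\times J$. If $\chi$ were also non-constant on a vertical segment, it would take some value $s'\neq s$ on a whole segment $I\times\{q\}$. This is impossible, since the two segments meet.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $T,S$ be bushy trees, $\Phi\colon T\times S\to X$ a bi-Lipschitz embedding, $q\in S$ and $\phi=\pi\Phi(\cdot,q)$. If $\phi$ is not constant, there are a closed subtree $C\subseteq T$ and a point $e\in L$ such that $\Phi(p,q)=(\phi(p),e)$ for $p\in C$, and $\phi$ factors through the projection $T\to C$. In all cases $\phi$ preserves medians.
\end{lemma}

\begin{proof}
Let $C_0$ be the set of $p\in T$ at which some $t_\gamma\Phi(\cdot,q)$ is not locally constant. For such $p$ and $\gamma$, Lemma~\ref{lem:key} shows that $t_\gamma\Phi$ is independent of the $S$-coordinate. So it is not locally constant at any point of $\{p\}\times S$, and $\Phi$ maps $\{p\}\times S$ into the leaf $\{\phi(p)\}\times L$. Apply Lemma~\ref{lem:L}(2) to a tripod in $S$ with center $q$. It shows that $e=\nu\Phi(p,q)$ is the same for all $p\in C_0$. Let $C$ be the closure of $C_0$.

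Any two points of $\bU$ lie on a line, so $\phi$ is constant on each arc whose interior misses $C$. Such an arc cannot have both ends in $C$, since they would have the same image under $\Phi(\cdot,q)$. So $C$ is a subtree and $\phi$ factors through the projection to it. Finally $\phi$ is injective on $C$, and both projections and continuous injections of trees preserve medians.
\end{proof}

Note that if $\phi$ is non-constant on two directions at $p$, then $p\in C$. Also $C$ contains every arc on which $\phi$ is injective.

\subsection{Families of slices}

A coarse embedding may collapse a vertical path in the cone. The next lemma therefore assumes no injectivity in the direction of $J$.

\begin{lemma}\label{lem:family}
Let $T\subset\bU$ be a bushy subtree containing $o$, let $J=[0,M]$, and let $\Phi\colon T\times J\to X$ be Lipschitz. Suppose each slice $\Phi(\cdot,q)$ is also a slice of a bi-Lipschitz embedding as in Lemma~\ref{lem:slice}. Put $\phi_q=\pi\Phi(\cdot,q)$. If $d(\phi_0(p),p)\leq1$ on the $5$-ball about $o$ in $T$, then $\Phi(\{o\}\times J)\subseteq\{o\}\times L$.
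\end{lemma}

\begin{proof}
Write $C_q$ and $e_q$ for the subtree and point given by Lemma~\ref{lem:slice}. In an $\R$-tree, if three points lie in different directions at $p$, then moving each of them by less than its distance to $p$ does not change their median. Since $\phi_0$ preserves medians, it is therefore the identity on the $3$-ball about $o$. We will show that $\phi_q(p)=p$ for all $q$ and all $p$ in the $1$-ball. Then $\pi$ is not locally constant at $\Phi(o,q)$, and the lemma follows from Lemma~\ref{lem:constant}.

Say that $x\in T$ {\em moves at time $q$} if $q'\mapsto\phi_{q'}(x)$ is not constant on any neighborhood of $q$ in $J$.

{\em Claim. If $x$ moves at time $q$, then $\Phi(\cdot,q)$ maps all but at most three directions at $x$ into the leaf $\{\phi_q(x)\}\times L$.}

If $\phi_q$ were non-constant on three directions at $x$, the remark about medians would show that $x$ does not move. So $\phi_q$ is equal to $\phi_q(x)$ on all but at most two directions. Suppose two of the directions where it is constant contain points $x_1,x_2$ with $\Phi(x_i,q)\notin Z$. Then $\phi_{q'}(x_1)=\phi_{q'}(x_2)=\phi_q(x)$ for $q'$ near $q$. Since $x\in[x_1,x_2]$ and medians are preserved, $\phi_{q'}(x)=\phi_q(x)$, so again $x$ does not move. This proves the claim.

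Now suppose that some $p$ in the $1$-ball moves, and let $q^*$ be the first time at which it does. Then $\phi_q(p)=p$ for $q\leq q^*$. By the claim there are directions $D_1,D_2,\ldots$ at $p$ which are mapped into $\{p\}\times L$ at time $q^*$. On their union $\Psi=\nu\Phi(\cdot,q^*)$ is bi-Lipschitz. Let $\sigma_j\subset D_j$ be a segment along which the distance to $p$ runs from $1$ to $2$. The sets $\Psi(\sigma_j)$ are then a definite distance apart.

Suppose $x\in\sigma_j$ moves at some time $q$. By the claim, some tripod in $D_j$ with center $x$ is mapped into a leaf at time $q$. It is also mapped into a leaf at time $q^*$, so Lemma~\ref{lem:L}(2) gives
\begin{equation}\label{eq:return}
\nu\Phi(x,q)=\Psi(x).
\end{equation}
Let $q_j$ be the largest time such that $\phi_q$ is the identity on $\sigma_j$ for all $q\leq q_j$. Then $q_j<q^*$ and $\sigma_j\subseteq C_{q_j}$. Points of $\sigma_j$ move at times arbitrarily near $q_j$, so \eqref{eq:return} and continuity give $e_{q_j}\in\Psi(\sigma_j)$.

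For all $j$ with at most one exception, there is an $i\neq j$ with $q_i\geq q_j$. Then $\phi_{q_j}$ is non-constant on both $D_i$ and $D_j$. Hence $p\in C_{q_j}$ and $\Phi(p,q_j)=(p,e_{q_j})$. The compact set $\Phi(\{p\}\times J)$ thus contains infinitely many points a definite distance apart, which is a contradiction.
\end{proof}

\subsection{Random trees}

\begin{proof}[Proof of Proposition~\ref{prop:continue}]
Suppose there are counterexamples $f_k$ with $r_k\to\infty$, where the conclusion fails at $y_k\in Q$. Replacing $f$ by $f_z$, we may assume $z=1$. Multiplying $f_k$ on the left by an element of $V$ does not change its error on $P\cap\Gamma$, so we may also assume $|f_k(1)|\leq r_k$. Let $J_k$ be a geodesic in $Q$ from $1$ to $y_k$. We form the cones of Section~\ref{sec:cones} with scales $r_k$.

Put $m_k=\lfloor\log r_k\rfloor$. Let $\Theta^0_k$ be a single root vertex, and obtain $\Theta_k^{i+1}$ from $\Theta_k^i$ by attaching $m_k$ paths of length $m_k\lceil r_k\rceil$ at every vertex. The tree $\Theta_k=\Theta_k^{m_k}$ has $\exp(O(\log^2r_k))$ vertices. Let $T$ be the union, over all fixed $i$, of the ultralimits of the rescaled trees $\Theta_k^i$. Then $T$ is bushy.

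Label the edges of $\Theta_k$ independently and uniformly by $u_1$ or $u_2$. Let $\lambda_k(p)\in U$ be the word read from the root to the vertex $p$. Let $\lambda_k'$ come from a second, independent labelling. For $q\in J_k$ define
\[
\Phi_{k,q}(p,s)=f_k\big(\lambda_k(p),\,q\lambda_k'(s)\big),\qquad p,s\in\Theta_k .
\]
These maps are uniformly Lipschitz. We claim that the labellings can be chosen so that they are also uniformly bi-Lipschitz at distances at least $\sqrt{r_k}$.

Take two points of $\Theta_k\times\Theta_k$ at $\ell^1$-distance $\ell$. The value at one of them involves at least $\ell/4$ labels which are not involved in the value at the other. Condition on all the remaining labels. Then one argument of $f_k$ is fixed, and the other is uniformly distributed over at least $2^{\ell/4}$ elements of $\Gamma$. The fibers of $f_k$ have size at most a constant $K$ depending on $\rho$. Choose $\epsilon>0$ so that for all $\ell$ a ball of radius $\epsilon\ell$ in $G$ has at most $2^{\ell/8}$ elements. The probability that the two values are within $\epsilon\ell$ of each other is then at most $K2^{-\ell/8}$. The sum of these bounds over all $q\in J_k$ and all pairs with $\ell\geq\sqrt{r_k}$ tends to $0$, which proves the claim. In the same way we may also arrange that no two paths which run away from the root, and diverge at a vertex, have the same first $\lceil\sqrt{r_k}\rceil$ labels after that vertex.

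With such labellings, the $\lambda_k$ induce an isometric embedding $T\subset\bU$ which takes the root to $o$. The maps $(p,q)\mapsto f_k(\lambda_k(p),q)$ induce a Lipschitz map $\Phi\colon T\times[0,M]\to X$; here we let $J_k$ stay at its endpoint once it gets there. Each slice of $\Phi$ is a slice of a bi-Lipschitz embedding $T\times T\to X$, namely a limit of maps $\Phi_{k,q}$.

The hypothesis on $h_{f_k}$ says that $\Phi(p,0)$ is within distance $1$ of $\{p\}\times L$ when $d(o,p)\leq5$. Since $\pi$ is $1$-Lipschitz, Lemma~\ref{lem:family} applies, and $\Phi(o,M)\in\{o\}\times L$. This contradicts $d(f_k(1,y_k),V)>r_k/2$.
\end{proof}

\begin{corollary}\label{cor:uniform}
For each $\rho$ there are constants $D_0,D_1$ such that every $\rho$-embedding $f\colon\Gamma\to G$ satisfies the following.
\begin{enumerate}
\item If $z\in\Gamma$ and $h_f$ is bounded on $z(U\times1)$, then $h_f(z)\leq D_0$.
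\item If $f$ is close to the identity on each finitely generated subgroup of $H\cap\Gamma$ and of $V\cap\Gamma$, then its displacement on $N\cap\Gamma$ is at most $D_1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $D_0$ be the constant $r_0$ of Proposition~\ref{prop:continue} for $Q=U$ and $M=1$. If the supremum $r$ of $h_f$ on the coset exceeded $D_0$, the proposition would bound it by $r/2$. This proves (1).

For (2), let $z\in N\cap\Gamma$. The coset $z(U\times1)$ is at bounded distance from the subgroup $z(U\times1)z^{-1}$ of $H\cap\Gamma$, so (1) applies. So does its mirror image. Thus $z^{-1}f(z)$ is within $D_0$ of both $H$ and $V$. Since $H\cap V=1$, there are only finitely many such elements.
\end{proof}

\section{Maps which preserve vertical cosets}\label{sec:vertical}

A map with bounded horizontal error on $V\cap\Gamma$ induces a coarse embedding $V_\Gamma\to A$, and there are many of those. In this section we show that if the error is also bounded along a few twist directions in $\Aut(A)$, then the induced map is close to a translation.

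Choose a finite set $\Omega$ of nontrivial powers of $B$-conjugates of $w$. We require it to contain three pairwise non-commuting elements $\omega_1,\omega_2,\omega_3$, and a positive power of each $a_i\omega_ja_i^{-1}$. This is possible because $n\geq4$. For $\omega\in\Omega$ define automorphisms
\[
\tau_\omega\colon b\mapsto b\omega,\qquad\tau'_\omega\colon b\mapsto\omega^{-1}b,
\]
which fix the other basis elements. They are conjugate in $G$ to powers of $(1,w)$. After raising the elements of $\Omega$ to a common power, we may assume that they all lie in $\Gamma$. Let $\cT$ be the set of these automorphisms. Each $\tau\in\cT$ lies in $N$, and $\tau(y_1,y_2)\tau^{-1}=(\tau y_1,\tau y_2)$.

\begin{lemma}\label{lem:invariant}
Let $\tau\in\cT$ and let $K$ be a finitely generated subgroup of $V_\Gamma$. Then the groups $\tau^k(K)$, $k\in\Z$, all lie in one finitely generated subgroup of $V_\Gamma$. The same holds for $A_\Gamma$.
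\end{lemma}

\begin{proof}
Let $\tau$ twist by $\omega$. The word $\tau^k(y)$ is obtained from $y$ by inserting copies of $\omega^{\pm k}$. So $\tau^k(y)y^{-1}$ is a product of elements $g\omega^{\pm k}g^{-1}$, where $g$ is a prefix of $y$. Choose $m>0$ so that $g\omega^mg^{-1}\in V_\Gamma$ for all prefixes $g$ of the generators of $K$, and adjoin these elements to $K$ to get $K'$. Then $\tau^{mk}(K)\leq K'$ for all $k$. The groups $\tau^i(K')$ with $0\leq i<m$ generate the required subgroup. The argument for $A_\Gamma$ is the same.
\end{proof}

\begin{proposition}\label{prop:vertical}
Let $f\colon\Gamma\to G$ be a $\rho$-embedding with $h_f\leq D$ on $(V\cap\Gamma)\langle\tau\rangle$ for all $\tau\in\cT$. Then there is a $g\in V$ such that $f$ is close to left multiplication by $g$ on $1\times K$, for every finitely generated $K\leq V_\Gamma$. The bound depends only on $K$, $\rho$ and $D$.
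\end{proposition}

\begin{proof}
Choose $\psi\colon V_\Gamma\to A$ with $d(f(1,y),(1,\psi(y)))\leq D$. On each finitely generated $K\leq V_\Gamma$ this is a quasi-isometric embedding. Let $\partial_\Gamma\subseteq\partial A$ be the union of the boundaries $\partial K$. We get an injective map $\partial_\Gamma\to\partial A$, written $\xi\mapsto\hat\xi$, which is continuous on each $\partial K$. Note that $\partial_\Gamma$ contains $v\omega^{\pm\infty}$ for all $v\in A$ and $\omega\in\Omega$. It is enough to find $g\in A$ with $\hat\xi=g\xi$ for all $\xi$. Indeed we may take $K$ nonabelian, and then every point of $K$ is near the median of three points of $\partial K$.

Fix $\tau\in\cT$, and define $\psi_k$ from $f_{\tau^{-k}}$ as $\psi$ was defined from $f$. The maps $\psi_k$ are coarse embeddings, uniformly in $k$, and $\psi_k\tau^k$ is close to $\tau^k\psi$. So the boundary map of $\psi_k$ sends $\tau^k\xi$ to $\tau^k\hat\xi$. With Lemma~\ref{lem:invariant} this gives the following principle.

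\begin{itemize}
\item[($*$)] Take four points of $\partial_\Gamma$, and consider either their cross-ratio or the distance between two lines they span. Apply $\tau^k$ and let $k$ tend to $+\infty$, or to $-\infty$. If the quantity stays bounded, or tends to $\pm\infty$, then it does the same for the four image points.
\end{itemize}

Remove the open $b$-edges from the Cayley tree of $A$, and call the components {\em blocks}. They correspond to the cosets of $B$. An end $\xi\notin\partial Y$ {\em leaves} the block $Y$ at some vertex $v$, by the letter $b$ or $b^{-1}$. The {\em position} of $\xi$ in $Y$ is this vertex, or $\xi$ itself if $\xi\in\partial Y$. The automorphism $\tau_\omega^k$ cancels no letters $b^{\pm1}$ and maps each block isometrically onto a block. If we identify $Y$ with its image, then an end leaving at $v$ by $b^{-1}$ changes its position to $v\omega^{-k}$. All other ends keep their positions. The same is true of $\tau'_\omega$, with $b$ in place of $b^{-1}$.

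For a block $Y=vB$, let $E_Y\subseteq\partial Y$ be the union of the Cantor sets $\partial K$, over all nonabelian finitely generated $K\leq V_\Gamma\cap vBv^{-1}$. It contains $v'\omega^{\pm\infty}$ for all $v'\in Y$ and $\omega\in\Omega$.

{\em Step 1. The image of $E_Y$ lies in the boundary of a single block $\hat Y$.}

Otherwise some $b$-edge separates two image points. By continuity there are then two image points $\hat\xi,\hat\xi'$ on its initial side and two image points $\hat\eta,\hat\eta'$ on its terminal side. Let $v$ be its terminal vertex, and take positions in the block of $v$. Under $\tau^k_\omega$ the position of $\hat\xi$ and $\hat\xi'$ is $v\omega^{-k}$, which tends to $v\omega^{-\infty}$ as $k\to\infty$. The position of $\hat\eta$ is either constant or equal to $v'\omega^{-k}$ with $v'\neq v$. In either case it tends to $v\omega^{-\infty}$ for at most one $\omega\in\{\omega_1,\omega_2,\omega_3\}$, and the same holds for $\hat\eta'$. So for some $\omega$ the distance between the lines $(\hat\xi,\hat\xi')$ and $(\hat\eta,\hat\eta')$ tends to infinity. The distance between $(\xi,\xi')$ and $(\eta,\eta')$ is constant, which contradicts ($*$).

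{\em Step 2. There is a $g_Y\in A$ with $\hat Y=g_YY$ and the following property. If $\xi\in\partial_\Gamma$ leaves $Y$ by the $b$-edge $\varepsilon$, then $\hat\xi$ leaves $\hat Y$ by $g_Y\varepsilon$.}

Let $\xi\in\partial_\Gamma$ leave $Y$ at $v$ by $b^{-1}$. Let $\omega\in\Omega$ and $\zeta\in E_Y-\{v\omega^{\pm\infty}\}$. Under $\tau_\omega^k$ the cross-ratio $[v\omega^\infty,v\omega^{-\infty};\zeta,\xi]$ tends to $\pm\infty$ as $k\to\pm\infty$. By ($*$) the same is true of the image points, and the first three of these are in $\partial\hat Y$. So the position of $\hat\xi$ in $\hat Y$ must move. That is, $\hat\xi$ leaves $\hat Y$ by $b^{-1}$ at some vertex $\hat v$, and the image of $v\omega^{\pm\infty}$ is $\hat v\omega^{\pm\infty}$. This holds for every $\omega\in\Omega$. If $\xi$ leaves by $b$, we get the corresponding statement from $\tau'_\omega$.

So $g_v=\hat vv^{-1}$ agrees with the boundary map at all the points $v\omega^{\pm\infty}$. An element of $A$ is determined by its values on $v\omega_1^{\pm\infty}$ and $v\omega_2^{\pm\infty}$, so $g_v$ does not depend on $\xi$. Since $va_i\omega_j^{\pm\infty}=v(a_i\omega_ja_i^{-1})^{\pm\infty}$, the choice of $\Omega$ also gives $g_{va_i}=g_v$. Thus $g_v$ is constant on $Y$.

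{\em Step 3. The element $g_Y$ does not depend on $Y$.}

Let $\varepsilon$ be a $b$-edge from $Y_1$ to $Y_2$, with terminal vertex $v$. Take $\xi\neq\xi'$ in $E_{Y_1}$ and $\omega\in\{\omega_1,\omega_2\}$. Under $\tau_\omega^k$, the distance between the lines $(\xi,\xi')$ and $(v\omega^{-\infty},v\omega^{\infty})$ is constant. By Step 2, the shortest path between the image lines leaves $\hat Y_1$ by $g_{Y_1}\varepsilon$ and enters $\hat Y_2$ by $g_{Y_2}\varepsilon$. If these edges are different, its label contains a subword $byb$ with $y\in B$, or $byb^{-1}$ with $1\neq y\in B$. The twist turns this into $b\omega^kyb$ or $b\omega^ky\omega^{-k}b^{-1}$. For at least one of $\omega_1,\omega_2$ the length is unbounded, which contradicts ($*$). Hence $g_{Y_1}=g_{Y_2}$.

Call the common value $g$. The map $\xi\mapsto g^{-1}\hat\xi$ preserves each side of every $b$-edge. So it fixes every end in $\partial_\Gamma$ which crosses infinitely many $b$-edges. If $K$ contains the element $u$ of Lemma~\ref{lem:generic}, which is not conjugate into $B$, then these ends are dense in $\partial K$. By continuity $\hat\xi=g\xi$ for all $\xi\in\partial_\Gamma$.
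\end{proof}

\section{Proof of Theorem~\ref{thm:continuation}}\label{sec:proof}

We first prove unique continuation for $N\cap\Gamma$, and then pass from one free factor to the next.

\subsection{Continuation along one stabilizer}

By Lemma~\ref{lem:invariant} there is a finitely generated $Q\leq A_\Gamma$ which contains $\tau^k(U)$ for all $\tau\in\cT$ and $k\in\Z$. Give $Q$ a finite generating set containing $u_1$ and $u_2$, and put
\[
\Bx(r,r')=\{(y_1,y_2)\in Q\times Q\mid |y_1|_Q\leq r,\ |y_2|_Q\leq r'\}.
\]
In this subsection $\rho$ is fixed, and $f\colon\Gamma\to G$ is any $\rho$-embedding.

\begin{lemma}\label{lem:limit}
There is a constant $D_2$ with the following property. Suppose $h_f$ is bounded on $Q\times1$, and $f$ has bounded displacement on a subset of $1\times Q$ which contains arbitrarily large balls of $Q$. Then $f$ is close to the identity on every finitely generated subgroup of $V\cap\Gamma$, and $|f(1)|\leq D_2$.
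\end{lemma}

\begin{proof}
For $z\in(V\cap\Gamma)\tau^k$ we have $z(U\times1)\subseteq(Q\times1)z$. So $h_f$ is bounded on this coset by \eqref{eq:error}, and $h_f(z)\leq D_0$ by Corollary~\ref{cor:uniform}(1). Proposition~\ref{prop:vertical} now gives $g\in V$. Let $D_2$ be its bound for $K=Q$ and $D=D_0$. We must show that $g=1$.

The elements $y^{-1}gy$ lie in a fixed finite set as $y$ runs over the given balls. Infinitely many of their centers give the same conjugate of $g$, and this conjugate then has a finite orbit under conjugation by $1\times Q$. Since $Q$ is a nonabelian subgroup of a free group, $g=1$.
\end{proof}

\begin{lemma}\label{lem:box}
For each $D\geq D_2$ there is an $R_0$ with the following property. If $r,r'\geq R_0$ and $f$ has displacement at most $D$ on $\Bx(r,r')$, then $f$ has displacement at most $D$ on $\Bx(r/2,10r)$.
\end{lemma}

\begin{proof}
Let $r_0$ be the constant of Proposition~\ref{prop:continue} for $Q$ and $M=550$. Put $s=r/50$; we may assume $s\geq\max(D,r_0)$. Since $h_f\leq s$ on $\Bx(r,0)$, the proposition gives $h_f\leq s/2$ on $\Bx(r-5s,11r)$. Apply it again at the scales $s/2,s/4,\ldots$ until the scale drops below $r_0$, each time using only the conclusion at $z$ itself. Each application halves the error and keeps the height of the box. The total loss of width is at most $10s$. So
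\[
h_f\leq r_0\quad\text{on }\Bx(4r/5,11r).
\]

Suppose now that there is a sequence of counterexamples with $r,r'\to\infty$. In each of them choose $z=(y_1,y_2)\in\Bx(r/2,10r)$ with displacement greater than $D$, and with $|y_2|_Q$ as small as possible. Then $|y_2|_Q>r'$. A neighbor of $z$ has displacement at most $D$, so the elements $f_z(1)$ are bounded. After passing to a subsequence, the maps $f_z$ converge pointwise to a $\rho$-embedding $f_\infty$. Its horizontal error is at most $r_0$ on all of $Q\times Q$, and $|f_\infty(1)|>D$.

We may also assume that geodesics in $Q$ from $1$ to $y_2^{-1}$ converge to a ray. By the minimality of $y_2$, the map $f_\infty$ has displacement at most $D$ on the ball of radius $j-1$ in $1\times Q$ about the $j$-th point of this ray. Lemma~\ref{lem:limit} then gives $|f_\infty(1)|\leq D_2$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:stabilizer}
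There is an $R$ such that every $\rho$-embedding $f\colon\Gamma\to G$ with displacement at most $\rho(0)$ on the $R$-ball in $\Gamma$ has displacement at most $D_1$ on $N\cap\Gamma$. Moreover $N\cap\Gamma$ has unique continuation.
\end{proposition}

\begin{proof}
Choose $D\geq\rho(0)$ and $R_0$ which work for both Lemma~\ref{lem:box} and its mirror image. For $r\geq2R_0$, the bound $D$ on the displacement passes from $\Bx(r,r)$ to $\Bx(r/2,10r)$. From there it passes to $\Bx(100r,5r)$, which contains $\Bx(5r,5r)$. So if the $R$-ball contains $\Bx(2R_0,2R_0)$, the displacement is at most $D$ on all of $Q\times Q$. By Lemma~\ref{lem:limit} and its mirror image, Corollary~\ref{cor:uniform}(2) now applies. This proves the first statement, and hence condition (a) of unique continuation. Condition (b) is also given by Corollary~\ref{cor:uniform}(2).
\end{proof}

\subsection{Changing the free factor}

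Our basis was arbitrary, so everything above applies to any basis $\beta$ of $F_n$. For $x\in\beta$, let $\Gamma(\beta,x)$ be the stabilizer in $\Gamma$ of the conjugacy class of $\langle\beta-\{x\}\rangle$. For the original basis, $N\cap\Gamma$ has index at most $2$ in $\Gamma(\beta,c)$.

\begin{lemma}\label{lem:next}
Let $f\colon\Gamma\to\Gamma$ be a coarse equivalence which is close to the identity on $\Gamma(\beta,x)$ for two different elements $x\in\beta$. Then the same is true for every $x\in\beta$.
\end{lemma}

\begin{proof}
Label $\beta$ so that the two elements are $a_1$ and $b$, and the element in question is $c$. Apply Lemma~\ref{lem:periodic} to $f$, with $\Delta=N\cap\Gamma$. Intersecting $\Xi$ with $\Delta\times\Gamma_0$, for $\Gamma_0\leq \Gamma$ torsion-free of finite index, we get the graph of a homomorphism $\varphi\colon N_1\to\Gamma$ which is close to $f$. Here $N_1$ has finite index in $N\cap\Gamma$, and we may shrink it so that it is normal.

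Suppose $g\in N_1$ lies in $\Gamma(\beta,a_1)$ or in $\Gamma(\beta,b)$. Then the sequence $g^{-j}\varphi(g)^j$ is bounded, so it repeats a value. Hence $\varphi$ fixes a nontrivial power of $g$.

Let $K$ be the group of all $y\in A$ such that $(y,1)$ lies in $N_1$ and is fixed by $\varphi$. For $x\in\{a_1,b\}$ put $B_x=\langle\beta-\{x,c\}\rangle$. Let $w_x\in B_x$ be the image of $w$ under a permutation of the basis of $A$ which takes $B$ to $B_x$. Twists by elements of $B_x$ preserve $\langle\beta-\{x\}\rangle$. So $K$ contains a nontrivial power of every $B_x$-conjugate of $w_x$. Roots in $A$ are unique, so an automorphism $\alpha$ of $A$ which fixes $K$ pointwise fixes all these conjugates. For $y\in B_x$, the element $y^{-1}\alpha(y)$ then centralizes all of them, and so it is trivial. The two groups $B_x$ generate $A$, so $\alpha=1$. Since $\varphi(V\cap N_1)$ centralizes $K\times1$, Lemma~\ref{lem:centralizer} shows that
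\[
\varphi(V\cap N_1)\leq V.
\]

Each $\tau\in\cT$ lies in $\Gamma(\beta,b)$, so $\varphi$ fixes some $\tau^m$ with $m>0$. Thus $\varphi(z)\in zV$ for $z\in(V\cap N_1)\langle\tau^m\rangle$. This group has finite index in $(V\cap\Gamma)\langle\tau\rangle$, so $h_f$ is bounded on the latter by \eqref{eq:error}. Let $g\in V$ be the element given by Proposition~\ref{prop:vertical}. The map $f$ is close to the identity on the nonabelian group $1\times(V_\Gamma\cap B)\leq\Gamma(\beta,b)$, which forces $g=1$.

So $f$ is close to the identity on each finitely generated subgroup of $V\cap\Gamma$. By the mirror image of this argument the same holds for $H\cap\Gamma$. The lemma follows from Corollary~\ref{cor:uniform}(2).
\end{proof}

We can now finish the proof of Theorem~\ref{thm:continuation}, and with it that of Theorem~\ref{thm:main}.

\begin{proof}
Fix $\rho$ and a basis $\beta$. By Proposition~\ref{prop:stabilizer} there is an $R$ such that any $\rho$-embedding with displacement at most $\rho(0)$ on the $R$-ball is close to the identity on each of the $n$ groups $\Gamma(\beta,x)$. Let $f\colon\Gamma\to\Gamma$ be a coarse equivalence of this kind. Call a basis {\em good} if $f$ is close to the identity on all $n$ of its groups, so that $\beta$ is good.

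Suppose $\beta'$ is obtained from a good basis by replacing $x$ with $xy$. Of the $n$ corank one free factors, only the one which omits $y$ changes. So $\beta'$ is good by Lemma~\ref{lem:next}. Inverting a basis element changes none of the factors. By Nielsen's theorem, every basis is good.

Thus for each $z\in\Gamma$ the map $f$ is close to the identity on $z(N\cap\Gamma)z^{-1}$. Equivalently, $f_z$ is close to the identity on $N\cap\Gamma$. Corollary~\ref{cor:uniform}(2) gives $d(f(z),z)=|f_z(1)|\leq D_1$. This proves condition (a). The same estimate applies to every $\rho$-embedding which is close to the identity on $\Gamma$, so (b) holds once $R\geq D_1$.
\end{proof}

\section{Coarse embeddings}

Proposition~\ref{prop:stabilizer} holds for all coarse embeddings $\Gamma\to\Out(F_n)$. A coarse inverse is needed only in Lemma~\ref{lem:periodic}, where it produces a map which is near the identity on a large ball. Our argument therefore does not decide whether every coarse embedding of $\Out(F_n)$ in itself is close to a left multiplication. Such an embedding is of top dimension in the spine of Outer space, and it would be interesting to know whether the duality established in \cite{BF,BSV} can take the place of the inverse.

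\end{document}
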